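\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conjecture}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{condition}[theo]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\Qb}{\overline{\Q}_2}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\cX}{\mathcal{X}}
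\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\nb}{\mathrm{nb}}
\newcommand{\bas}{\mathrm{bas}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Completed cohomology at the prime $2$]{Completed cohomology of orthogonal and quaternionic groups at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Calegari--Emerton conjectures for $p=2$, with integral coefficients and after localization at a generic Hecke eigensystem, for cocompact congruence lattices in $\Sp(a,b)$ and for those defined by quadratic forms in $\mathrm{O}(a,b)$, $4\mid b$. The rank is arbitrary. The proof compares complex conjugation with Frobenius elements on the cohomology of unitary Shimura varieties.
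\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Completed cohomology is defined for every arithmetic locally symmetric space, but the proofs of the Calegari--Emerton vanishing conjecture by $p$-adic Hodge theory need the space to be an algebraic variety. This paper treats two families of groups of unbounded rank whose symmetric spaces are in general not Hermitian: $\Sp(a,b)$, and $\mathrm{O}(a,b)$ with $4\mid b$. We show that their mod $2$ cohomology at a generic eigensystem lies in the middle degree at every level. The Calegari--Emerton conjectures for $p=2$ at these eigensystems follow. The proof realizes the spaces as real loci of unitary Shimura varieties. It uses Smith theory \cite{TV}, Igusa stacks \cite{DHKZ1,DHKZ2}, the spectral action of Fargues and Scholze \cite{FS} and the Sen operator \cite{Sen}.

\subsection{Main results}

Fix a totally real field $F\neq\Q$ and a real place $\tau$ of $F$. Let $\bH$ be the isometry group of a space $W$ which has signature $(a,b)$ at $\tau$, with $a,b\geq1$, and is positive definite at the other real places. We allow two kinds of spaces.
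\begin{itemize}
\item[(O)] $W$ is a quadratic space over $F$ and $4\mid b$. We put $m=a+b$ and $k=b$.
\item[(Sp)] $W$ is a hermitian space over a totally definite quaternion algebra $D$ over $F$. We put $m=2(a+b)$ and $k=2b$.
\end{itemize}
The symmetric space $\mathcal{D}_{\bH}$ has real dimension $d=k(m-k)$. The group $\bH(F_\tau)$ has discrete series, so the Borel--Wallach invariants are $l_0=0$ and $q_0=d/2$. Put $n=\lfloor m/2\rfloor$. A compact open subgroup $U\subset\bH(\A_F^\infty)$ will be called neat if all the groups $\bH(F)\cap hUh^{-1}$ are torsion free. In that case
\[
Y_U=\bH(F)\backslash\big(\mathcal{D}_{\bH}\times\bH(\A_F^\infty)/U\big)
\]
is a closed manifold.

\begin{definition}
Let $p$ be a prime and $U^p$ a level away from $p$. The completed homology and cohomology groups are
\[
\widetilde{H}_i(U^p)=\varprojlim_{U_p}H_i(Y_{U^pU_p},\Z_p),\qquad
\widetilde{H}^i(U^p)=\varprojlim_s\varinjlim_{U_p}H^i(Y_{U^pU_p},\Z/p^s).
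\]
\end{definition}

For our groups, \cite[Conjecture 1.5]{CE} reads as follows.

\begin{conjecture}[Calegari--Emerton]\label{ConjCE}
One has $\widetilde{H}_i(U^p)=0$ for $i>q_0$. The $\Z_p[[U_p]]$-module $\widetilde{H}_{q_0}(U^p)$ has codimension $0$ and no $p$-torsion. For $i<q_0$ the codimension of $\widetilde{H}_i(U^p)$ is larger than $q_0-i$.
\end{conjecture}

For Shimura varieties the vanishing above $q_0$ is a theorem. Scholze \cite{Sch} treated compactly supported cohomology in Hodge type, and Hansen and Johansson \cite{HJ} treated pre-abelian type. Rodr\'iguez Camargo \cite{RC} computed the geometric Sen operator and obtained the vanishing after inverting $p$ for all Shimura data, and He \cite{He} made it integral. Lan and Pan \cite{LP} proved vanishing below the middle degree at sufficiently regular infinitesimal characters.

After localization at a generic maximal ideal of the Hecke algebra one expects more: all the cohomology should lie in the degrees $q_0,\dots,q_0+l_0$. This is the vanishing required by the method of Calegari and Geraghty \cite{CG}. Caraiani and Scholze \cite{CS} proved it for a class of compact unitary Shimura varieties; see \cite{YZ} for abelian type. Our main theorem is the analogue for the manifolds $Y_U$ and $p=2$.

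Let $S$ be a finite set of finite places containing those above $2$. We assume that for $u\notin S$ the group $\bH(F_u)$ is the isometry group of an $m$-dimensional quadratic or symplectic space $W_u$, and that $U=U_S\prod_{u\notin S}U_u$ with $U_u$ the stabilizer of a self-dual lattice. Let $\T_{\bH}$ be the spherical Hecke algebra outside $S$, and let $\m$ be the kernel of a homomorphism $\T_{\bH}\to\overline{\F}_2$. At $u\notin S$ this homomorphism comes from an unramified principal series. Call its parameters $\beta_1,\dots,\beta_r\in\overline{\F}_2^\times$, where $r$ is the Witt index of $W_u$. We say that a continuous representation
\[
\rb_\m\colon\Gal_F\to\GL_{2n}(\overline{\F}_2)
\]
is \emph{attached to} $\m$ if, for all $u\notin S$, it is unramified at $u$ and the eigenvalues of $\rb_\m(\Fr_u)$ are $\beta_1^{\pm1},\dots,\beta_r^{\pm1},1,\dots,1$.

\begin{definition}
An element of $\GL_{2n}(\overline{\F}_2)$ is \emph{very regular} if its eigenvalues are $\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}$, where
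\begin{itemize}
\item[(a)] $\prod_i\alpha_i^{k_i}\neq1$ for every non-zero $(k_i)\in\{0,\pm1\}^n$;
\item[(b)] the quotient of any two entries of the list $1,\alpha_1^{\pm1},\dots,\alpha_n^{\pm1}$ has order larger than $m$.
\end{itemize}
\end{definition}

\begin{condition}[GEN]\label{CondGEN}
There is a representation $\rb_\m$ attached to $\m$ such that:
\begin{enumerate}
\item $\rb_\m$ is irreducible;
\item $\rb_\m(c'c)$ is very regular for some pair of complex conjugations $c,c'\in\Gal_F$ at $\tau$;
\item in case (Sp) with $ab$ odd, $\rb_\m$ preserves no non-zero quadratic form.
\end{enumerate}
\end{condition}

\begin{theo}[Theorem \ref{TheoVanishing}]\label{TheoIntro}
Suppose that $\m$ satisfies \textup{(GEN)}. Then for every neat level $U$ as above
\[
H^i(Y_U,\F_2)_\m=0\quad\text{for }i\neq q_0.
\]
In particular $H^*(Y_U,\Z_2)_\m$ is torsion free, and every mod $2$ class at $\m$ lifts to characteristic zero.
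\end{theo}

The theorem imposes no condition on $U$ or on $\rb_\m$ at the places of $S$, so it applies to the whole $2$-adic tower.

\begin{cor}[Corollary \ref{CoroCE}]
If $\m$ satisfies \textup{(GEN)}, then $\widetilde{H}_i(U^2)_\m$ and $\widetilde{H}^i(U^2)_\m$ vanish for $i\neq q_0$, and $\widetilde{H}_{q_0}(U^2)_\m$ is finite free over $\Z_2[[U_2]]$ for small $U_2$. Thus Conjecture \ref{ConjCE} holds for $p=2$ after localization at any such $\m$ in the support of cohomology.
\end{cor}

\begin{remark}
These results do not settle Conjecture \ref{ConjCE} for the groups considered. The method needs $p=2$, because it uses the fixed points of complex conjugation. It says nothing about eigensystems that fail (GEN). It also misses the groups $\mathrm{O}(a,b)$ with $ab$ even and neither $a$ nor $b$ divisible by $4$; the obstruction appears in Lemma \ref{LemCocycle}.
\end{remark}

\begin{remark}
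Part (2) of (GEN) combines genericity with a residual oddness assumption, in the spirit of those used for $2$-adic automorphy lifting \cite{Th}. Suppose that the image of $\rb_\m$ is $\Sp_{2n}(\F_{2^s})$, with $s$ large in terms of $n$. Then (GEN) holds as soon as $\rb_\m(c)$ lies in the largest class of involutions, the class of the element exchanging the two halves of a symplectic basis.

Smaller images also qualify. Let $L/F$ be a cyclic CM extension of degree $2n$ and $\psi$ a mod $2$ character of $\Gal_L$ with $\psi^c=\psi^{-1}$. Suppose that, above some totally split place of $F$, the character $\psi$ ramifies at exactly two places, with inertia of large prime order. Then $\Ind\psi$ satisfies (1) and (2).
\end{remark}

We now describe the proof. After choosing a CM extension $E/F$, the space $W$ gives a hermitian space over $E$ and a unitary Shimura variety of complex dimension $d$. This variety descends to a variety $X$ over $F$, and $Y_U$ is a union of components of $X(\mathbb{R})$. The ideal $\m$ transfers to an ideal $\n$ of the Hecke algebra of $X$. Let $\OO$ be a large unramified extension of $\Z_2$. By Smith theory, the Tate cohomology of $c$ on $H^*(X,\OO(q_0))_\n$ controls the parity of the degrees in which $H^*(Y_U,\F_2)_\m$ lives. Parity is enough, since it excludes torsion and so reduces the problem to characteristic zero.

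Let $t$ be the odd order part of $c'c$. As $c$ inverts $t$, only the $t$-invariants contribute to the Tate cohomology of $c$. We show that they are concentrated in degree $d$, and call them $Z$. They are spanned by the components of the basic locus at a suitable inert place, and Frobenius permutes these components. The main step carries this information from the finite place to the real place.

\begin{theo}[Theorem \ref{TheoConj}]
There is an inert place $u$ and a Frobenius element $\Fr_u$ which acts on $Z$ as an involution, making it a direct summand of a permutation module, and such that $c$ and $\Fr_u$ are conjugate as automorphisms of $Z/4Z$.
\end{theo}

The two involutions are not conjugate in the Galois group. We compare them by splitting $Z$ integrally into weight spaces for a maximal torus of $\GL_m$. The ratio of the two involutions acts on each weight space by a Hecke operator, and we prove that this operator is a coboundary. The Galois action does not separate the weight spaces at self-dual eigensystems, so we pass to congruent eigensystems of very generic weight, where the Sen operator does separate them.

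\begin{remark}
The Hecke-equivariant Smith theory of Section \ref{SecReal} is that of Treumann and Venkatesh \cite{TV}, who used it to transfer eigensystems from a fixed subgroup to the ambient group. The descent of $X$ to $F$ is due to Blasius and Guerberoff \cite{BG}. Xiao and Zhu \cite{XZ} discovered that basic cycles account for the generic Tate classes; Proposition \ref{PropInert} is an integral form of this for our varieties. Congruence relations were derived from the spectral action in \cite{Ko,DHKZ1,DHKZ2}. Their use in Proposition \ref{PropWeights} to determine a Galois action follows an idea of \cite{BLR,Ne}.
\end{remark}

\subsection{Overview of the paper}

Section \ref{SecPrelim} contains linear algebra. In Section \ref{SecReal} we construct $X$ and $\n$ and prove the Smith theory criterion. In Section \ref{SecCong} we study Frobenius elements at split and inert places. Section \ref{SecConj} compares complex conjugation with Frobenius, and Section \ref{SecCompleted} deduces the main results.

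\section{Preliminaries}\label{SecPrelim}

Throughout, $\F$ is a finite field of characteristic $2$ and $\OO=W(\F)$. Frobenius elements are geometric.

\subsection{Involutions of lattices}

For an involution $s$ of a module $L$ we write $\widehat{H}^j(s,L)$ for the Tate cohomology of the group of order $2$ acting through $s$. It depends only on the parity of $j$.

\begin{lem}\label{LemMod4}
Let $L$ be a finite free $\OO$-module with an involution $s$. Then $\widehat{H}^1(s,L)=0$ if and only if $L/(4L+(1-s)L)$ is free over $\OO/4$. In particular this property depends only on the action of $s$ on $L/4L$.
\end{lem}
\begin{proof}
The group $\widehat{H}^1(s,L)=\ker(1+s)/(1-s)L$ is the torsion submodule of $L/(1-s)L$, and it is killed by $2$.
\end{proof}

\subsection{Covariants of matrices and of bilinear forms}\label{SubsecCov}

Let $\OO'$ be a domain of characteristic zero and $\sV$ the standard representation of $\GL_m$ over $\OO'$. We consider two $\GL_m$-schemes $\mathcal{M}$, each with an equivariant map $A\colon\mathcal{M}\to\GL_m$.
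\begin{itemize}
\item In the \emph{split case}, $\mathcal{M}=\GL_m$ with the conjugation action, and $A$ is the identity map.
\item In the \emph{inert case}, $\mathcal{M}$ is the scheme of non-degenerate bilinear forms $B$ on $\sV$, and $A$ is defined by $B(x,y)=B(y,Ax)$.
\end{itemize}
Let $\cC$ be the algebra of equivariant morphisms $\mathcal{M}\to\End(\wedge^k\sV)$, and put $\Phi=\wedge^kA\in\cC$. Let $\cZ\subset\cC$ be the central subalgebra generated by the coefficients of the characteristic polynomial of $A$. Let $\cJ\subset\cC$ be the ideal spanned by the products $s\otimes s'$, where $s$ and $s'$ are equivariant morphisms from $\mathcal{M}$ to $\wedge^k\sV$ and to its dual. Since $\mathcal{M}$ is integral, an identity in $\cC$ can be checked at the geometric generic point.

\begin{lem}\label{LemSplitCov}
In the split case, let $a_1,\dots,a_m$ be the eigenvalues of $A$. For a $k$-element subset $I$ put $a_I=\prod_{i\in I}a_i$, and let $\delta=\prod_{I\neq I'}(a_I-a_{I'})\in\cZ$. For every $P\in\OO'[T]$ there is $Q\in\cZ[T]$ such that
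\[
Q(a_I)=\delta\prod_{i\in I}P(a_i)\ \text{ for all }I,\qquad Q(\Phi)\in\delta\,\cC.
\]
\end{lem}
\begin{proof}
Take for $Q$ the Lagrange interpolation polynomial. The factor $\delta$ clears the denominators, so its coefficients are symmetric polynomials in the $a_i$. At the generic point $Q(\Phi)=\delta\cdot\wedge^kP(A)$.
\end{proof}

In the inert case $A$ preserves $B$ and has determinant $1$. At the generic point its eigenvalues are distinct. They are $a_1^{\pm1},\dots,a_n^{\pm1}$, together with $1$ if $m$ is odd. Put $s_i=a_i+a_i^{-1}$. Symmetric polynomials in the $s_i$ belong to $\cZ$. Recalling that $k$ is even, we can define
\[
z=\prod_i(s_i-2)\prod_{i\neq j}(s_i-s_j)\in\cZ,\qquad
R(T)=\frac{\det(T-\Phi)}{(T-1)^{\binom{n}{k/2}}}\in\cZ[T].
\]

\begin{lem}\label{LemInertCov}
In the inert case $(\Phi-1)R(\Phi)=0$, and $z^NR(\Phi)\in\cJ$ for some $N$.
\end{lem}
\begin{proof}
We work at the generic point. The space $\sV$ is the $B$-orthogonal sum of planes $\langle x_i,y_i\rangle$, and of a line if $m$ is odd. Here $x_i,y_i$ are isotropic eigenvectors of $A$ with $B(x_i,y_i)=1$ and $B(y_i,x_i)=a_i$. The operator $\Phi$ is semisimple. Its fixed space has the basis $\bigwedge_{i\in I}(x_i\wedge y_i)$, for $I\subset\{1,\dots,n\}$ of size $k/2$. If $\Pi$ is the projector onto the fixed space, then $R(\Phi)=R(1)\Pi$. This gives the first identity.

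View $B$ in $\sV^\vee\otimes\sV^\vee$ and its inverse in $\sV\otimes\sV$. Apply $(A+A^{-1})^j$ to the first factor and project to the exterior square. This gives equivariant morphisms, defined over $\Z$,
\[
\beta^{(j)}=\sum_is_i^j\beta_i\in\wedge^2\sV^\vee,\qquad
\omega^{(j)}=\sum_is_i^j\omega_i\in\wedge^2\sV,
\]
where $\beta_i=(1-a_i)\,x_i^\vee\wedge y_i^\vee$ and $\omega_i=(a_i^{-1}-1)\,x_i\wedge y_i$. Since $\langle\beta_i,\omega_i\rangle=s_i-2$,
\[
\Pi=\sum_{|I|=k/2}\ \prod_{i\in I}(s_i-2)^{-1}\ \Big(\bigwedge_{i\in I}\omega_i\Big)\otimes\Big(\bigwedge_{i\in I}\beta_i\Big).
\]
Inverting the Vandermonde matrix expresses $\omega_i$ and $\beta_i$ through the $\omega^{(j)}$ and $\beta^{(j)}$ with $0\leq j<n$. Hence $\Pi$ is a linear combination of the elements
\[
(\omega^{(j_1)}\wedge\dots\wedge\omega^{(j_{k/2})})\otimes(\beta^{(j'_1)}\wedge\dots\wedge\beta^{(j'_{k/2})})\in\cJ
\]
with coefficients in $\Z[s_1,\dots,s_n][1/z]$. The formula for $\Pi$ is symmetric in the indices $i$, and so are these coefficients. Therefore $z^N\Pi\in\cJ$ for large $N$.
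\end{proof}

\section{Real points of unitary Shimura varieties}\label{SecReal}

In this section we embed $Y_U$ in the real locus of a Shimura variety and relate the two cohomologies.

\subsection{Set up}\label{SubsecSetUp}

Fix $\m$ satisfying (GEN). In case (Sp), scaling the form by an element of $F$ which is negative only at $\tau$ exchanges $a$ and $b$. So we may assume that $4\mid k$, except in case (Sp) with $ab$ odd.

Let $\rb$ be the $m$-dimensional representation obtained from $\rb_\m$ by taking the square root of every matrix entry, and adding the trivial character if $m$ is odd. We call $\rb(g)$ very regular if $\rb_\m(g)$ is. This property is unchanged when $g$ is replaced by $g^2$. Choose $\F$ large enough to contain the entries and the eigenvalues of all the $\rb(g)$. From now on Hecke algebras have coefficients in $\OO$, and $\m$ has residue field $\F$.

Choose a CM quadratic extension $E/F$ which is linearly disjoint from the field cut out by $\rb$, and which embeds in $D$ in case (Sp). Extend $\tau$ to an embedding $\overline{F}\subset\C$ such that $c$ is induced by complex conjugation. We define an $m$-dimensional hermitian space $V$ over $E$ and an $E$-antilinear map $J$ on it.
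\begin{itemize}
\item In case (O), $V=W\otimes_FE$ and $J$ is conjugation.
\item In case (Sp), write $D=E\oplus jE$ with $je=\overline{e}j$. Then $V=W$ with the $E$-component of its form, and $J$ is right multiplication by $j$.
\end{itemize}
In both cases $J$ is a similitude with totally positive multiplier and $J^2\in F^\times$. So $\theta(g)=JgJ^{-1}$ is an involution of $\bG=\mathrm{U}(V)$, with fixed group $\bH$. The space $V$ has signature $(m-k,k)$ at $\tau$. Let $\mathcal{D}$ be the space of negative $k$-planes in $V\otimes_E\C$. The map $J$ acts antiholomorphically on $\mathcal{D}$, with fixed locus $\mathcal{D}_{\bH}$.

Enlarge $S$ so that it consists of all the places above a finite set of rational primes, outside of which $E/\Q$ and all the data above are unramified. Let $K=\prod_uK_u\subset\bG(\A_F^\infty)$ be neat and $\theta$-stable. We assume that $K_u$ is hyperspecial with $K_u^\theta=U_u$ for $u\notin S$, and that $K_2=\prod_{u\mid2}K_u$ is a pro-$2$ group. Put $Y=Y_{K^\theta}$.

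For $x\in\mathcal{D}$ let $h_x(w)$ act by $w/\overline{w}$ on $x$ and trivially on $x^\perp$. This defines a Shimura datum of abelian type for $\mathrm{Res}_{F/\Q}\bG$, with reflex field $E$. We have $\theta(h_x(\overline{w}))=h_{Jx}(w)$, so $\theta$ identifies the complex conjugate datum with the given one. By functoriality of canonical models, the Shimura variety of level $K$ descends to $F$; see \cite{BG}. We obtain a smooth projective variety $X$ over $F$ of dimension $d$ such that complex conjugation acts on
\[
X(\C)=\bG(F)\backslash\big(\mathcal{D}\times\bG(\A_F^\infty)/K\big)
\]
by $\sigma[x,g]=[Jx,\theta(g)]$. The Hecke correspondences are defined over $E$, and $\Gal(E/F)$ acts on them through $\theta$.

\begin{lem}\label{LemComponents}
The natural map identifies $Y$ with a union of components of $X(\C)^\sigma$.
\end{lem}
\begin{proof}
Let $[x,h]$ and $[x',h']$ in $Y$ have the same image. Then $\gamma x=x'$ and $\gamma h\in h'K$ for some $\gamma\in\bG(F)$. The element $\gamma^{-1}\theta(\gamma)$ fixes $x$ and lies in $hKh^{-1}$, so it is trivial by neatness. Thus $\gamma\in\bH(F)$, and the map is injective. It is an immersion between closed manifolds of dimension $d$, so its image is open and closed.
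\end{proof}

\subsection{Transfer of eigensystems}

Let $\T_{\bG}$ be the spherical Hecke algebra of $\bG$ outside $S$. For $u\notin S$ there are two cases. If $u$ splits in $E$, then $\bG(F_u)=\GL(W_u)$ and $\theta$ is the inverse of the adjoint. If $u$ is inert, then $\bG(F_u)$ is the unitary group of $W_u\otimes_{F_u}E_u$ and $\theta$ is conjugation. In both cases the $\theta$-fixed points of $\bG(F_u)/K_u$ are the self-dual lattices of $W_u$. They are all isometric, as $u\nmid2$, so
\begin{equation}\label{eqFixed}
(\bG(F_u)/K_u)^\theta=\bH(F_u)/U_u.
\end{equation}
For $T\in\T_{\bG}^\theta$ let $\Br(T)\in\T_{\bH}$ be the restriction of the function $T$ to $\bH$.

\begin{lem}\label{LemTransfer}
There is a $\theta$-stable maximal ideal $\n\subset\T_{\bG}$ with residue field $\F$ such that $\Br(\n\cap\T_{\bG}^\theta)\subset\m$, and such that for every place $v$ of $E$ outside $S$ the base change Satake parameter of $\n$ at $v$ has the same eigenvalues as $\rb(\Fr_v)$.
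\end{lem}
\begin{proof}
Fix $u\notin S$. Let $P\subset\bG(F_u)$ be the stabilizer of a maximal flag of isotropic subspaces of $W_u$ and of their orthogonals. It is a $\theta$-stable parabolic subgroup, and $P^\theta$ is a minimal parabolic subgroup of $\bH(F_u)$. The Levi quotient of $P$ is $\GL_1^r\times\GL_{m-2r}\times\GL_1^r$ if $u$ splits, and $(E_u^\times)^r\times\mathrm{U}_{m-2r}$ if $u$ is inert. Consider the unramified character of $P$ which is trivial on the block of size $m-2r$ and has parameters
\[
(\beta_1^{1/2},\dots,\beta_r^{1/2},\beta_r^{-1/2},\dots,\beta_1^{-1/2}),\qquad\text{respectively}\qquad(\beta_1,\dots,\beta_r).
\]
It is $\theta$-invariant, and its restriction to $P^\theta$ has parameters $(\beta_1,\dots,\beta_r)$. Modulus characters are trivial mod $2$. Let $f_u$ be the right $K_u$-invariant extension of this character to $\bG(F_u)=PK_u$, and put $f=\prod_{u\notin S}f_u$.

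The function $f$ is a $\theta$-invariant Hecke eigenfunction with the required Satake parameters. Let $\n$ be its annihilator. The restriction of $f$ to $\bH$ is an eigenfunction with annihilator $\m$. The eigenvalue of $T$ on $f$ is $\sum_{gK}T(g)f(g)$. If $T$ is $\theta$-invariant, the cosets not fixed by $\theta$ cancel in pairs. By \eqref{eqFixed} the remaining sum is the eigenvalue of $\Br(T)$.
\end{proof}

A \emph{coefficient module} is a finitely generated $\OO$-module $\Xi$ with a continuous action of $K_2\rtimes\langle\theta\rangle$. It defines a lisse sheaf on $X$, because the tower over $E$ obtained by shrinking $K_2$ is a Galois cover of $X$ with this group. We write
\[
H^i(\Xi)=H^i_{\text{\'et}}(X_{\overline{F}},\Xi(q_0))_\n.
\]
The group $\Gal_F$ acts $\OO$-linearly on $H^i(\Xi)$. The subgroup $\Gal_E$ commutes with $\T_{\bG}$, and the elements outside $\Gal_E$ are $\theta$-semilinear.

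\subsection{Smith theory}

\begin{prop}\label{PropSmith}
Suppose that $\widehat{H}^j(c,H^i(\OO))=0$ whenever $i+j$ is odd. Then $H^i(Y,\F)_\m=0$ for $i\not\equiv q_0\pmod2$.
\end{prop}
\begin{proof}
For a closed manifold $M$ with an involution $\sigma$, let $\widehat{H}^*_\sigma(M)$ be the Tate hypercohomology of its cochain complex with coefficients in $\OO$. It vanishes if $\sigma$ acts freely, and restriction to $M^\sigma$ is an isomorphism. If $\sigma$ acts trivially, there is a natural isomorphism $\widehat{H}^e_\sigma(M)=\bigoplus_{i\equiv e}H^i(M,\F)$, the congruence being mod $2$. By Lemma \ref{LemComponents} we get a surjection
\begin{equation}\label{eqSmith}
\widehat{H}^{q_0+1}_\sigma(X(\C))\longrightarrow\bigoplus_{i\not\equiv q_0}H^i(Y,\F).
\end{equation}

The algebra $\T_{\bG}^\theta$ acts on the source, and \eqref{eqSmith} carries $T$ to $\Br(T)$. Indeed, we may assume that $T$ is the characteristic function of a $\theta$-stable union $\Sigma$ of double cosets. Then $T=\pi_{2*}\pi_1^*$ for $\sigma$-equivariant finite coverings $\pi_1,\pi_2\colon X'\to X(\C)$. The fibres of $\pi_2$ over $Y$ are copies of $\Sigma/K$, on which $\sigma$ acts by $\theta$. So $\pi_2^{-1}(Y)$ is the disjoint union of a part where $\sigma$ acts freely, which contributes zero, and a part where it acts trivially. By \eqref{eqFixed} the latter is the correspondence defining $\Br(T)$.

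Put $\n_0=\n\cap\T_{\bG}^\theta$. As $\n$ is $\theta$-stable, it is the only prime of $\T_{\bG}$ over $\n_0$. We get a spectral sequence
\[
\widehat{H}^j\big(\sigma,H^i(X(\C),\OO)_\n\big)\Longrightarrow\widehat{H}^{i+j}_\sigma(X(\C))_{\n_0}.
\]
Because of the Tate twist, $c$ acts on $H^i(\OO)$ as $(-1)^{q_0}\sigma$. The hypothesis therefore says that the terms with $i+j\equiv q_0+1$ vanish. So the source of \eqref{eqSmith} vanishes at $\n_0$. Since $\Br(\n_0)\subset\m$, the target vanishes at $\m$.
\end{proof}

\section{Congruence relations}\label{SecCong}

We now apply the identities of Section \ref{SubsecCov} to the Frobenius elements acting on $H^i(\Xi)$.

\subsection{The spectral action}\label{SubsecSpectral}

Let $u\notin S$ be a place with $F_u=\Q_\ell$, and let $v$ be a place of $E$ above $u$. Let $\OO'$ be the ring of integers of $\OO[1/2](\sqrt{\ell})$. Write $G=(\mathrm{Res}_{F/\Q}\bG)_{\Q_\ell}$, and let $\mu$ be the Hodge cocharacter. The dual group $\widehat{G}$ is a product of copies of $\GL_m$, one of which corresponds to $u$. We identify this copy with $\GL(\sV)$ in such a way that the representation of $\widehat{G}$ defining the Hecke operator $T_\mu$ below is $\wedge^k\sV$. We use the algebra $\cC$ of the split case if $u$ splits in $E$, and that of the inert case otherwise.

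Let $\cX$ be the adic space of $X$ over $\C_\ell$. Let $\cX^{\nb}\subset\cX$ be the complement of the basic Newton stratum defined by the Hodge--Tate period map. It is closed and stable under all Hecke correspondences. We use three known results.

\begin{itemize}
\item[(I)] The Shimura variety at infinite level at $\ell$ is the fibre product over $\Bun_G$ of an Igusa stack and the flag variety \cite[Theorem I]{DHKZ2}. Let $\Xi$ be finite, and let $\cF$ be the pushforward of $\Xi\otimes\OO'$ from the Igusa stack to $\Bun_G$. There is a Hecke and $W_{E_v}$-equivariant isomorphism
\[
R\Gamma(\cX,\Xi\otimes\OO'(q_0))[d]\cong R\Gamma(K_\ell,i_1^*T_\mu\cF),
\]
where $i_1$ is the inclusion of the locus of trivial bundles. The filtration of the left side by Newton strata comes from the filtration of $\cF$ by the strata of $\Bun_G$. See \cite[Section 5]{DHKZ2}, and \cite[Theorem IV and Theorem 8.5.7]{DHKZ1} for Hodge type.

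\item[(II)] Perfect complexes on the stack of $L$-parameters of $G$ over $\OO'$ act on sheaves on $\Bun_G$, and the tautological vector bundles act as the Hecke operators, compatibly with the Weil group actions \cite[Theorem X.0.1]{FS}. This applies to $2$-adic coefficients because $\pi_1(\widehat{G})$ is torsion free.

\item[(III)] A function on the stack of $L$-parameters acts on the compact induction of the trivial representation of $K_\ell$ through its restriction to unramified parameters and the Satake isomorphism. This follows from the case of tori and the compatibility with parabolic induction \cite[Sections IX.6 and IX.7]{FS}.
\end{itemize}

\begin{prop}\label{PropSpectral}
Let $\Xi$ be finite. The algebra $\cC$ acts on $H^i(\cX,\Xi(q_0))\otimes\OO'$ and on $H^i(\cX^{\nb},\Xi(q_0))\otimes\OO'$. The element $\Phi$ acts as $\Fr_v$, and $\cZ$ acts by the Hecke operators at $u$ given by the Satake isomorphism. If $u$ is inert, then $\cJ$ acts by zero on the cohomology of $\cX^{\nb}$.
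\end{prop}
\begin{proof}
Evaluation at a lift of $\Fr_u$ maps the stack of $L$-parameters to $\mathcal{M}/\GL_m$. In the inert case we use here that the non-identity coset of the $L$-group of a unitary group is the scheme of non-degenerate bilinear forms, and that the square of $B$ is $\pm A$. As $k$ is even, $\Fr_v$ acts on the bundle $\wedge^k\sV$ by $\Phi$ in both cases. By (II), $\cC$ acts on the functor $T_\mu$. The first assertions now follow from (I) and (III).

Suppose that $u$ is inert. The Kottwitz invariant of $\mu$ is the class of $k$ in $\Z/2$, which is zero. So the basic bundle for $\mu$ is the trivial one. By (I), the cohomology of $\cX^{\nb}$ is obtained by replacing $\cF$ with the cone $\cF'$ of $i_{1!}i_1^*\cF\to\cF$. A generator of $\cJ$ is an endomorphism of $\wedge^k\sV$ which factors through the trivial line bundle. Its action on $i_1^*T_\mu\cF'$ therefore factors through $i_1^*\cF'=0$.
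\end{proof}

Let $\Gamma$ be the largest quotient of $\Gal_F$ which is unramified at the finite places outside $S$ and in which the image of $\ker\rb$ is a pro-$2$ group. Let $\Delta\subset\Gamma$ be the image of $\Gal_E$; it has index $2$. Places of degree one have density one. So, by Chebotarev's theorem, the Frobenius elements at places $u$ as above are dense in $\Gamma$. Those at split places are dense in $\Delta$, and those at inert places are dense in $\Gamma\setminus\Delta$.

\begin{lem}
The action of $\Gal_F$ on $H^i(\Xi)$ factors through $\Gamma$.
\end{lem}
\begin{proof}
We may assume that $\Xi$ is finite. The action is unramified outside $S$. Let $u$ be split with $\rb(\Fr_v)=1$. By Proposition \ref{PropSpectral} and the Cayley--Hamilton identity for $\Phi$, the operator $\Fr_v$ is killed by a polynomial congruent to a power of $T-1$ modulo $\n$. So it is unipotent. Hence $\ker\rb\cap\Gal_E$ acts through a $2$-group.
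\end{proof}

\subsection{Split places}\label{SubsecSplit}

A regular dominant weight $\lambda$ of $\GL_m$ is called \emph{lacunary} if the numbers $\nu_j=\lambda_j+m-j$ satisfy
\begin{equation}\label{eqLacunary}
\sum_jn_j\nu_j\neq0\quad\text{for all non-zero }(n_j)\in\{0,\pm1,\pm2\}^m\text{ with }\sum_jn_j=0.
\end{equation}
An example is $\nu_j=5^{m-j}$. The condition is stable under duality. A coefficient module $\Xi$ is \emph{lacunary} if it is free over $\OO$, and the representation $\Xi\otimes\Qb$ of $K_2$ is a sum of inductions, from open subgroups, of irreducible algebraic representations whose highest weight is lacunary at every embedding of $F$.

Let $\Xi$ be lacunary, and let $\T$ be the image of $\T_{\bG}$ in the endomorphisms of $M=H^d(\Xi)\otimes_\OO\Qb$. By Matsushima's formula $M=\bigoplus_xM_x$ is the sum of its eigenspaces, indexed by the $\OO$-algebra maps $x\colon\T\to\Qb$. If $\T$ is non-zero, it is a reduced finite flat local $\OO$-algebra with residue field $\F$ and an involution $\theta$.

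By base change \cite[Corollaire 5.3]{La} and \cite[Theorem 3.2.3]{CH}, there is for each $x$ a semisimple representation $\rho_x\colon\Gal_E\to\GL_m(\Qb)$, unramified outside $S$, with two properties.
\begin{itemize}
\item For almost all split $u$ as above, the eigenvalues of $\ell^{(1-m)/2}\rho_x(\Fr_v)$ are the Satake parameters of $x$, in the coordinates of Section \ref{SubsecSpectral}.
\item It is Hodge--Tate at the places above $2$, and its weights at each embedding satisfy \eqref{eqLacunary}.
\end{itemize}
The semisimplified reduction of $\rho_x$ is $\rb|_{\Gal_E}$, so $\rho_x$ factors through $\Delta$.

Write $\rho=(\rho_x)_x$, and let $\chi\colon\Gamma\to\Z_2^\times$ be the power of the cyclotomic character with $\chi(\Fr_u)=\ell^{m-1}$. For $g\in\Delta$ and $\gamma\in\Gamma\setminus\Delta$ we have $\tr\rho(g)\in\T$ and
\begin{equation}\label{eqTheta}
\theta(\tr\rho(g))=\tr\rho(\gamma g\gamma^{-1})=\chi(g)\tr\rho(g^{-1}).
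\end{equation}
Indeed, $\tr\rho(\Fr_v)$ is a standard Hecke operator at $v$, and for $g=\Fr_v$ all three terms of \eqref{eqTheta} are the corresponding operator at the conjugate place. Put
\[
r_x=\wedge^k\rho_x\otimes\chi^{-k/2}.
\]

\begin{prop}\label{PropSplit}
Let $\Xi$ be lacunary and $\gamma\in\Delta$.
\begin{enumerate}
\item The characteristic polynomial of $r_x(\gamma)$ annihilates $\gamma$ on $M_x$.
\item Suppose that $\rb(\gamma)$ has distinct eigenvalues, and that $r_x(\gamma)$ has distinct eigenvalues for every $x$. Label the latter by the $k$-element sets $I$ of eigenvalues of $\rb(\gamma)$. Let $p_I(\gamma)$ be the projector on $M$ which, on each $M_x$, cuts out the $\gamma$-eigenspace with label $I$. Then $p_I(\gamma)$ preserves the image $L$ of $H^d(\Xi)$ in $M$.
\end{enumerate}
\end{prop}
\begin{proof}
The hypotheses of (2) are open, and $p_I(\gamma)$ depends continuously on $\gamma$. So in both parts we may assume that $\gamma=\Fr_v$ at a split place. Part (1) then follows from Proposition \ref{PropSpectral} and the Cayley--Hamilton identity.

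For (2), choose $P\in\OO[T]$ whose reduction takes the value $1$ on $I$ and $0$ on the other eigenvalues of $\rb(\gamma)$. Let $\delta$ and $Q$ be as in Lemma \ref{LemSplitCov}. By Proposition \ref{PropSpectral}, the image of $Q(\Fr_v)$ on $H^d(\Xi/2^j)\otimes\OO'$ is contained in that of $\delta$, for every $j$. By compactness the same holds on $H^d(\Xi)\otimes\OO'$. The operator $\delta$ is invertible on $M$, so $\delta^{-1}Q(\Fr_v)$ preserves $L\otimes\OO'$.

On the eigenspace with label $I'$ in $M_x$, this operator is the scalar $\prod_{i\in I'}P(a_i)$, where the $a_i$ are the Satake parameters of $x$. The scalar reduces to $1$ if $I'=I$ and to $0$ otherwise. Hence the $2^j$-th powers of the operator converge to $p_I(\gamma)$, which therefore preserves $L\otimes\OO'$. Finally $p_I(\gamma)$ is invariant under $\Gal(\Qb/\OO[1/2])$, because the labels are defined over $\F$. So it preserves $L$.
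\end{proof}

\subsection{Inert places}

\begin{prop}\label{PropInert}
Let $\gamma\in\Gamma\setminus\Delta$ with $\rb(\gamma)$ very regular. For a coefficient module $\Xi$, let $Z^i_\gamma(\Xi)$ be the largest direct summand of $H^i(\Xi)$ on which $\gamma^2-1$ is topologically nilpotent.
\begin{enumerate}
\item One has $Z^i_\gamma(\Xi)=0$ for $i\neq d$. Hence $Z^d_\gamma$ is an exact functor and preserves freeness over $\OO$.
\item The element $\gamma^2$ acts trivially on $Z^d_\gamma(\Xi)$.
\item One has $\widehat{H}^1(\gamma,Z^d_\gamma(\OO))=0$. If $\gamma=\Fr_u$ with $F_u=\Q_\ell$, then $Z^d_\gamma(\OO)$ is a direct summand of a permutation module for $\gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
\textit{Step 1.} Suppose first that $\gamma=\Fr_u$, so that $\gamma^2=\Fr_v$, and that $\Xi$ is finite. Then $Z^i_\gamma(\Xi)$ is the localization of $H^i(\cX,\Xi(q_0))$ at the maximal ideal $\mathfrak{p}=(\n,\Fr_v-1)$ of $\T_{\bG}[\Fr_v]$. As $\rb(\Fr_v)$ is very regular, $z$ and $R(1)$ are non-zero modulo $\n$. So $z$ and $R(\Fr_v)$ are units at $\mathfrak{p}$. Lemma \ref{LemInertCov} and Proposition \ref{PropSpectral} give (2), and also
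\[
H^*(\cX^{\nb},\Xi(q_0))_{\mathfrak{p}}=0.
\]
Thus $Z^i_\gamma(\Xi)$ is the localization at $\mathfrak{p}$ of the cohomology of the pair $(\cX,\cX^{\nb})$.

\textit{Step 2.} We compute the cohomology of this pair on the special fibre. The integral canonical model at $v$ is smooth and projective \cite{Ki,MP}. By its extension property the descent datum of Section \ref{SubsecSetUp} extends, so $X$ has a smooth projective model over $\OO_{F_u}$. Let $\overline{X}$ be the geometric special fibre and $\overline{X}^{\bas}$ its basic Newton stratum. This closed subset is stable under $\Fr_u$, since isomorphisms of Shimura data respect Newton strata. The basic element is trivial, so the dimension formula for Newton strata \cite{SZ} gives $\dim\overline{X}^{\bas}=d/2$.

The set $\cX^{\nb}$ has the same rank one points as the tube over $\overline{X}\setminus\overline{X}^{\bas}$, and hence the same cohomology. By \cite[Theorem 3.5.13]{Hu} and smoothness, this is the cohomology of $\overline{X}\setminus\overline{X}^{\bas}$. Therefore
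\begin{equation}\label{eqBasic}
Z^i_\gamma(\Xi)=H^i_{\overline{X}^{\bas}}(\overline{X},\Xi(q_0))_{\mathfrak{p}}.
\end{equation}
By purity this vanishes for $i<d$. Transposition of Hecke operators inverts Satake parameters, so it fixes $\n$. Poincar\'e duality then gives the vanishing for $i>d$.

\textit{Step 3.} For finite $\Xi$, any $\gamma$ acts on $H^*(\Xi)$ as some $\Fr_u$ with $\rb(\Fr_u)=\rb(\gamma)$. So (1) and (2) hold for all $\gamma$. They follow for all $\Xi$ by passing to the limit.

\textit{Step 4.} Let $\gamma=\Fr_u$. By purity, $H^d_{\overline{X}^{\bas}}(\overline{X},\OO(q_0))$ is free on the irreducible components of $\overline{X}^{\bas}$ of dimension $d/2$, and $\Fr_u$ permutes this basis. The ideal $\mathfrak{p}$ is stable under conjugation by $\Fr_u$. So by \eqref{eqBasic} the lattice $Z^d_\gamma(\OO)$ is a direct summand of a permutation module for a finite cyclic group, which we may take of even order. It thus has trivial $H^1$ for this group. Inflation is injective on $H^1$, so $\widehat{H}^1(\gamma,Z^d_\gamma(\OO))=0$.

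For general $\gamma$, choose $\Fr_u$ with $\rb(\Fr_u)=\rb(\gamma)$ which acts as $\gamma$ on $H^d(\OO/4)$. By (1), the lattices $Z^d_\gamma(\OO)$ and $Z^d_{\Fr_u}(\OO)$ have the same reduction mod $4$, with the same involution. Lemma \ref{LemMod4} gives (3).
\end{proof}

\section{The action of complex conjugation}\label{SecConj}

The goal of this section is to verify the hypothesis of Proposition \ref{PropSmith}.

\subsection{The Tate part of cohomology}

Let $t\in\Delta$ be the odd part of the element $c'c$ of (GEN). It has finite order, since $\Gamma$ has an open pro-$2$ subgroup. We have $ctc=t^{-1}$, and $\rb(t)=\rb(c'c)$ is very regular.

Recall that a group of odd order acting on a surjection of pro-$2$ groups induces a surjection on fixed points. By the choice of $E$, the pro-$2$ group $\ker\rb\subset\Gamma$ surjects onto $\Gal(E/F)$. So there is $\phi\in\ker\rb$ which commutes with $t$ and is not in $\Delta$. Put
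\[
C=\{g\in\Delta\cap\ker\rb: gt=tg\},\qquad h=c\phi^{-1}\in\Delta.
\]
The element $h$ inverts $t$, and $h^2\in C$. Both $h$ and $\phi$ normalize $C$.

\begin{definition}
The \emph{Tate part} of the cohomology of $\Xi$ is the direct summand $Z(\Xi)=H^d(\Xi)^t$.
\end{definition}

\begin{lem}\label{LemTatePart}
One has $H^i(\Xi)^t=0$ for $i\neq d$. The functor $Z$ is exact and preserves freeness. On $Z(\Xi)$ the element $\phi$ acts as an involution, and $C$ acts through an abelian group. Finally, $\widehat{H}^1(\phi,Z(\OO))=0$.
\end{lem}
\begin{proof}
For $g\in C$, apply Proposition \ref{PropInert} to $\gamma=tg\phi$. The element $g\phi$ commutes with $t$ and lies in a pro-$2$ group, so $Z^i_\gamma(\Xi)=H^i(\Xi)^t$. In particular $(g\phi)^2=1$ on $Z(\Xi)$ for all $g\in C$. So conjugation by $\phi$ acts by inversion on the image of $C$, which is therefore abelian. The other claims follow by taking $g=1$.
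\end{proof}

\subsection{Characters of the centralizer}

Until Section \ref{SubsecMain}, let $\Xi$ be lacunary with $\T\neq0$, in the notation of Section \ref{SubsecSplit}. Let $\Omega\subset\F^\times$ be the set of the $m$ eigenvalues of $\rb(t)$. For $\alpha\in\Omega$ let $e_\alpha\in\OO[\langle t\rangle]$ be the idempotent for the Teichm\"uller lift of $\alpha$. It has rank one in each $\rho_x$. So
\[
\psi_\alpha\colon C\to\T^\times,\qquad\psi_\alpha(g)=\tr\rho(ge_\alpha),
\]
is a character with trivial reduction. By \eqref{eqTheta} and the relation $hth^{-1}=t^{-1}$,
\begin{equation}\label{eqPsi}
\psi_\alpha(\phi g\phi^{-1})=\theta(\psi_\alpha(g)),\qquad\psi_\alpha(hgh^{-1})=\psi_{\alpha^{-1}}(g).
\end{equation}

\begin{lem}\label{LemSen}
Let $(n_\alpha)\in\{0,\pm1,\pm2\}^\Omega$ be non-zero with $\sum n_\alpha=0$. For every $x$, the character $x\circ\prod_\alpha\psi_\alpha^{n_\alpha}$ of $C$ has infinite order. Its kernel thus has Haar measure zero.
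\end{lem}
\begin{proof}
Let $\mathfrak{h}$ be the Lie algebra of the compact $2$-adic Lie group $\rho_x(\Delta)$, and let $\mathfrak{g}\subset M_m(\C_2)$ be its $\C_2$-span. Let $\mathbf{M}$ be the identity component of the Zariski closure of $\rho_x(\Delta)$. Then $\mathfrak{g}\subset\Lie\mathbf{M}$ is stable under conjugation by $\mathbf{M}$. By \cite[Theorem 1]{Sen}, $\mathfrak{g}$ contains a Sen operator, that is, a semisimple element whose eigenvalues are the Hodge--Tate weights at one embedding.

The element $\rho_x(t)$ has finite order, so it normalizes a maximal torus $\mathbf{T}\subset\mathbf{M}$ \cite[Theorem 7.5]{St}. A conjugate $\Theta$ of the Sen operator lies in $\mathfrak{g}\cap\Lie\mathbf{T}$. It has distinct eigenvalues, so $\mathbf{T}$ has $m$ weight lines, and $\rho_x(t)$ permutes them. A cycle of length $r\geq2$ would give two eigenvalues of $\rho_x(t)$ whose quotient has order $r\leq m$. This is excluded because $\rb(t)$ is very regular. So $\rho_x(t)$ commutes with $\Theta$.

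The group $\rho_x(C)$ is the centralizer of $\rho_x(t)$ in $\rho_x(\Delta\cap\ker\rb)$, so its Lie algebra is $\mathfrak{h}^t$. By averaging over $t$, this Lie algebra spans $\mathfrak{g}^t$, which contains $\Theta$. The linear form $\sum_\alpha n_\alpha\tr(\,\cdot\,e_\alpha)$ does not vanish on $\Theta$, by \eqref{eqLacunary}. Its restriction to $\mathfrak{h}^t$ is the derivative of our character, which is therefore non-zero.
\end{proof}

\subsection{Integral weight spaces}

For a $k$-element subset $I\subset\Omega$ put $r_I=\chi^{-k/2}\prod_{\alpha\in I}\psi_\alpha$. The space of $r_x$ is a sum of lines indexed by these subsets, and $C$ acts on the line $I$ by $x\circ r_I$. Call $I$ \emph{symmetric} if it is a union of $k/2$ pairs $\{\alpha,\alpha^{-1}\}$ with $\alpha\neq1$. As $k$ is even and $\rb(t)$ is very regular, $t$ acts trivially on the line $I$ exactly when $I$ is symmetric.

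The element $h$ exchanges the eigenlines $\alpha$ and $\alpha^{-1}$ of $t$. So it acts on a symmetric line $I$ by $x(u_I)$, where
\begin{equation}\label{equI}
u_I=\prod_{\{\alpha,\alpha^{-1}\}\subset I}(-w_\alpha)\in\T^\times,\qquad w_\alpha=w_{\alpha^{-1}}=\psi_\alpha(h^2)/\chi(h).
\end{equation}

\begin{prop}\label{PropWeights}
There are orthogonal $\T$-linear idempotents $p_I$ of $Z(\Xi)$, indexed by the symmetric subsets $I$ and with sum $1$, such that
\[
\phi\,p_I=p_I\,\phi\qquad\text{and}\qquad h=\sum_Iu_Ip_I\quad\text{on }Z(\Xi).
\]
They preserve $Z(\Xi')$ for every coefficient submodule $\Xi'\subset\Xi$ of finite index.
\end{prop}
\begin{proof}
Put $Z_x=M_x^t$.

\textit{Step 1.} We decompose $Z_x$ under $C$. Let $C^\circ$ be the set of $g\in C$ such that, for every $x$, the values $x(r_I(g))$ are distinct as $I$ runs over all $k$-element subsets. It is open and dense by Lemma \ref{LemSen}, so it generates $C$. For $g\in C^\circ$ the matrix $r_x(tg)$ has distinct eigenvalues. By Proposition \ref{PropSplit} (1), $tg$ is diagonalizable on $M_x$. The space $Z_x$ is the sum of the eigenspaces whose eigenvalue reduces to $1$, that is, those with symmetric label.

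The group $C$ acts on $Z_x$ through an abelian group, so $Z_x$ is a sum of characters of $C$. Let $\psi$ be one of them. At each $g\in C^\circ$ it agrees with some $x\circ r_I$ with $I$ symmetric. So $C$ is the union of the closed subgroups $\ker(\psi^{-1}\cdot x\circ r_I)$. One of them is open, and then the others have measure zero by Lemma \ref{LemSen}. The open one must be all of $C$. We conclude that
\[
Z_x=\bigoplus_{I\text{ symmetric}}Z_{x,I},
\]
where $C$ acts on $Z_{x,I}$ by $x\circ r_I$.

\textit{Step 2.} Let $p_I$ be the projector onto $\bigoplus_xZ_{x,I}$. It is the restriction of $p_I(tg)$ for any $g\in C^\circ$. By Proposition \ref{PropSplit} (2), applied to $\Xi$ and to $\Xi'$, it preserves the lattices $Z(\Xi)$ and $Z(\Xi')$. By \eqref{eqPsi}, $\phi$ maps $Z_{x,I}$ to $Z_{x\circ\theta,I}$. So $\phi$ commutes with $p_I$.

\textit{Step 3.} We compute $h$. By \eqref{eqPsi} it preserves $Z_{x,I}$, and there $h^2=x(r_I(h^2))=x(u_I)^2$. It remains to exclude the eigenvalue $-x(u_I)$. Suppose that it occurs, and let $g\in C$. Then $-x(u_Ir_I(g))$ is an eigenvalue of $hg$ on $M_x$. By Proposition \ref{PropSplit} (1) it is an eigenvalue of $r_x(hg)$. This matrix acts on the line $I$ by the opposite scalar, and it preserves the sum of the other lines. So the eigenvalue occurs in that sum. Squaring, we find $I'\neq I$ with
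\[
x\big(u_I^2\,r_I(g)^2\big)=x\big(r_{I'}((hg)^2)\big)=x\big(r_{I'}(h^2)\,r_{I'}(g)\,r_{I'^{-1}}(g)\big).
\]
Thus $C$ is covered by finitely many cosets of the kernels of the characters $x\circ(r_I^2\,r_{I'}^{-1}\,r_{I'^{-1}}^{-1})$ with $I'\neq I$. These kernels have measure zero by Lemma \ref{LemSen}, a contradiction.
\end{proof}

\subsection{A cocycle computation}

A unit of $\T$ is a \emph{coboundary} if it has the form $y/\theta(y)$ with $y\in\T^\times$. The coboundaries form a group. The next lemma is the only place where we use parts (1) and (3) of (GEN) and the assumption $4\mid b$ of case (O), beyond the evenness of $k$.

\begin{lem}\label{LemCocycle}
Every $u_I$ is a coboundary.
\end{lem}
\begin{proof}
\textit{Step 1.} We construct a sesquilinear form. Let $\cA\subset\prod_xM_m(\Qb)$ be the $\T$-algebra generated by $\rho(\Delta)$. The $\rho_x$ are semisimple, so $\cA$ is the quotient of $\T[\Delta]$ by the kernel of the trace form. By \eqref{eqTheta}, the rule $(yg)^*=\theta(y)\chi(g)g^{-1}$ for $y\in\T$ and $g\in\Delta$ defines an anti-involution of $\cA$. It satisfies $e_\alpha^*=e_{\alpha^{-1}}$.

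Since $e_\alpha$ has rank one and traces lie in $\T$, we have $e_\alpha\cA e_\alpha=\T e_\alpha$. The representation $\rb_\m$ is irreducible and has the same image on $\Gal_E$ as on $\Gal_F$. So for $\alpha,\beta\in\Omega\setminus\{1\}$, Burnside's theorem gives elements of $e_\alpha\cA e_\beta$ and $e_\beta\cA e_\alpha$ whose product has unit trace. These provide matrix units. Hence, for $e=\sum_{\alpha\neq1}e_\alpha$, we have $e\cA e=\End_\T(N)$ with $N$ free of rank $2n$.

As $\T$ is local, the Skolem--Noether theorem gives a perfect form $B\colon N\times N\to\T$, linear in the first variable and $\theta$-semilinear in the second, for which $*$ is the adjoint. It is unique up to a unit, so there is $\varepsilon\in\T^\times$ with
\[
\theta(B(y',y))=\varepsilon B(y,y'),\qquad\varepsilon\,\theta(\varepsilon)=1.
\]
If $g\in\Delta$ commutes with $e$, then $B(gy,gy')=\chi(g)B(y,y')$. This applies to $h$.

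\textit{Step 2.} Let $y$ generate $e_\alpha N$. Then $hy$ generates $e_{\alpha^{-1}}N$, so $s=B(y,hy)$ is a unit. We have
\[
\chi(h)s=B(hy,h^2y)=\theta(\psi_\alpha(h^2))\,B(hy,y).
\]
Applying $\theta$ gives $w_\alpha=\varepsilon^{-1}\theta(s)/s$. By \eqref{equI}, $u_I$ equals $(-\varepsilon)^{-k/2}$ up to a coboundary. As $\varepsilon^2=\varepsilon/\theta(\varepsilon)$, this proves the lemma when $4\mid k$.

\textit{Step 3.} In the remaining case $m=2n$, so $e=1$ and $N$ is a representation of $\Delta$ lifting $\rb$. We show that $-\varepsilon$ is a coboundary. Consider the $\T^\theta$-linear map $\nu\colon\T\to\T$ given by $\nu(f)=f+\varepsilon^{-1}\theta(f)$. Then
\[
B(y+y',y+y')=B(y,y)+B(y',y')+\nu(B(y,y')).
\]
Let $\mathcal{Q}\subset\T$ be the $\T^\theta$-module generated by the values $B(y,y)$. It contains $\nu(\T)$. Let $\mathfrak{a}$ be the maximal ideal of $\T^\theta$. The map
\[
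N\to\mathcal{Q}/(\nu(\T)+\mathfrak{a}\mathcal{Q}),\qquad y\mapsto B(y,y),
\]
is additive and $\Delta$-invariant. It factors through $\overline{N}=N\otimes_\T\F$, because $B(fy,fy)=f\theta(f)B(y,y)$. The representation $\overline{N}$ is irreducible and non-trivial, so it has no coinvariants and the map is zero. By Nakayama's lemma $\mathcal{Q}=\nu(\T)$.

Suppose that $\ker\nu$ contains no unit. For $y\in N$ write $B(y,y)=\nu(f)$, and let $q(y)\in\F$ be the reduction of $f$. This is well defined and $\Delta$-invariant. By the formulas above, $q$ is a quadratic form on $\overline{N}$ whose polar form is the reduction of $B$. This contradicts part (3) of (GEN). So $\nu(f)=0$ for some unit $f$, that is, $-\varepsilon=\theta(f)/f$.
\end{proof}

\subsection{Comparison with Frobenius}\label{SubsecMain}

\begin{theo}\label{TheoConj}
The involutions $c$ and $\phi$ of $Z(\OO)/4$ are conjugate by an $\OO$-linear automorphism. Moreover, $\widehat{H}^j(c,H^i(\OO))=0$ unless $i=d$ and $j$ is even.
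\end{theo}
\begin{proof}
Choose an algebraic representation with lacunary highest weights, defined over a finite extension of $\OO[1/2]$, and a $K_2$-stable $\OO$-lattice $\xi$ in it. Let $K'\subset K_2$ be an open subgroup acting trivially on $\xi/4$. Put
\[
\Xi=\Ind_{K'}^{K_2\rtimes\langle\theta\rangle}\xi.
\]
This is a lacunary coefficient module. Any $\OO$-linear surjection $\xi\to\OO/4$ induces a surjection of $\Xi$ onto the trivial module $\OO/4$. Let $\Xi'$ be its kernel. By Lemma \ref{LemTatePart},
\[
Z(\Xi)/Z(\Xi')=Z(\OO/4)=Z(\OO)/4.
\]
If $Z(\Xi)=0$, the first claim is empty. Otherwise write $u_I=y_I/\theta(y_I)$ by Lemma \ref{LemCocycle}, and put $\iota=\sum_Iy_Ip_I$. By Proposition \ref{PropWeights} this is an automorphism of both $Z(\Xi)$ and $Z(\Xi')$, and
\[
\iota\,\phi\,\iota^{-1}=\sum_Iy_I\,\theta(y_I)^{-1}p_I\,\phi=h\phi=c.
\]
This proves the first claim.

By Lemmas \ref{LemMod4} and \ref{LemTatePart} we get $\widehat{H}^1(c,Z(\OO))=0$. The element $t$ has odd order and is inverted by $c$. So, after an unramified extension of scalars, $c$ permutes freely the non-trivial eigenspaces of $t$ on $H^i(\OO)$. Hence $\widehat{H}^j(c,H^i(\OO))=\widehat{H}^j(c,H^i(\OO)^t)$, and $H^i(\OO)^t=0$ for $i\neq d$.
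\end{proof}

To obtain the form stated in the introduction, take a Frobenius element $\Fr_u$ so close to $t\phi$ that both have the same image in the quotient of $\Gamma$ by an open normal subgroup $\Gamma'\subset\Delta\cap\ker\rb$ acting trivially on $H^d(\OO)/4$. By the Schur--Zassenhaus theorem we may conjugate $\Fr_u$ by $\Gamma'$ so that its odd part is $t$. Then $Z^d_{\Fr_u}(\OO)=Z(\OO)$, and Proposition \ref{PropInert} applies.

\section{Completed cohomology}\label{SecCompleted}

It remains to pass from parity to concentration in one degree, and then to take the limit over levels.

\subsection{Vanishing at finite level}

\begin{theo}\label{TheoVanishing}
If $\m$ satisfies \textup{(GEN)} and $U$ is neat, then $H^i(Y_U,\F)_\m=0$ for $i\neq q_0$.
\end{theo}
\begin{proof}
Enlarging $S$ replaces the localization by a larger direct summand of cohomology. So we may assume that $S$ is as in Section \ref{SubsecSetUp}.

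\textit{Step 1.} Let $U=K^\theta$ with $K$ as in Section \ref{SubsecSetUp}. As $d$ is even, Theorem \ref{TheoConj} and Proposition \ref{PropSmith} show that $H^i(Y,\F)_\m=0$ for $i\not\equiv q_0\pmod2$.

Let $\xi$ be a $U_2$-stable $\OO$-lattice in a non-zero algebraic representation of $\mathrm{Res}_{F/\Q}\bH$ whose highest weights are all regular. Since $U_2$ is a pro-$2$ group, $\xi/2$ is a successive extension of copies of the trivial module $\F$. All connecting maps between localized cohomology groups vanish by parity, so
\[
\dim H^i(Y,\xi/2)_\m=\operatorname{rank}(\xi)\cdot\dim H^i(Y,\F)_\m.
\]
Torsion in $H^*(Y,\xi)_\m$ would contribute to $H^*(Y,\xi/2)_\m$ in two consecutive degrees. So $H^i(Y,\xi)_\m$ is free, and its rank is the dimension above. But $Y$ is compact, $l_0=0$ and the highest weights are regular, so $H^i(Y,\xi)[1/2]=0$ for $i\neq q_0$ by \cite{VZ} and \cite[Chapter III, Theorem 5.1]{BW}. Hence $H^i(Y,\F)_\m=0$ for $i\neq q_0$.

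\textit{Step 2.} Let $U$ be any neat level. Choose $K$ as above, small at $S$ and normalized by $U$, so that $K^\theta$ is an open normal subgroup of $U$. The Hochschild--Serre spectral sequence of $Y_{K^\theta}\to Y_U$ gives $H^i(Y_U,\F)_\m=0$ for $i<q_0$. The spherical double cosets of $\bH$ are stable under inversion, so $\T_{\bH}$ is self-adjoint for Poincar\'e duality mod $2$. This gives the vanishing for $i>q_0$.
\end{proof}

The maximal ideals over $\OO$ lying above a given one over $\Z_2$ are Galois conjugate. So Theorem \ref{TheoIntro} follows, the statement on torsion being a consequence of the universal coefficient sequence.

\subsection{The Calegari--Emerton conjectures}

\begin{cor}\label{CoroCE}
Suppose that $\m$ satisfies \textup{(GEN)}, that $U_2$ is a pro-$2$ group and that $U^2U_2$ is neat. Then $\widetilde{H}_i(U^2)_\m=\widetilde{H}^i(U^2)_\m=0$ for $i\neq q_0$, and $\widetilde{H}_{q_0}(U^2)_\m$ is free over $\Z_2[[U_2]]$ of rank
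\[
r=\dim_{\F_2}H^{q_0}(Y_{U^2U_2},\F_2)_\m.
\]
\end{cor}
\begin{proof}
The vanishing holds at every finite level, hence in the limits. Let $U_2'\subset U_2$ be open and normal. The chain complex of $Y_{U^2U_2'}$, localized at $\m$, is a perfect complex over the local ring $\Z_2[U_2/U_2']$. Its derived reduction modulo the maximal ideal computes $H_*(Y_{U^2U_2},\F_2)_\m$, which lies in degree $q_0$. So a minimal model of the complex is a free module of rank $r$ in degree $q_0$, and its formation commutes with passing to a quotient of $U_2/U_2'$. The inverse limit over $U_2'$ is therefore free of rank $r$ over $\Z_2[[U_2]]$.
\end{proof}

\end{document}
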